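# The forced pendulum can be degenerate

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the degeneracy problem for the periodically forced pendulum. For every $a>0$, $T>0$ and $\kappa\in\mathbb R$ there is a real-analytic $T$-periodic function $h$ such that $x''+\kappa x'+a\sin x=h(t)+c$ has a $T$-periodic solution only for $c=0$. For $c=0$ the periodic solutions foliate the $(t,x)$-plane. This follows from a solution of the inverse problem for the exact bifurcation function: for short periods, it can be any sufficiently small real periodic function that is holomorphic in a suitable strip.

## 1. Introduction

The Malkin–Melnikov method finds periodic solutions of a periodically forced system as zeros of a bifurcation function. In its degree-theoretic form, developed in Makarenkov's thesis [8], the zeros need not be simple, but the function must be nonzero on the boundary of some set. This leaves a basic question. Can the *exact* bifurcation function vanish identically, so that a whole circle of periodic solutions exists under forcing?

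The classical test case is the pendulum
$$x''+\kappa x'+a\sin x=h(t)+c, \tag{1}$$
where $a>0$ and $h$ is continuous and $T$-periodic. Let $I(h)$ be the set of $c\in\mathbb R$ for which (1) has a $T$-periodic solution. The following is known; see the survey [11].

- $I(h)$ is a nonempty compact interval (Castro [2], Dancer [3], Mawhin–Willem [12], Fournier–Mawhin [5]). It contains $0$ if $\kappa=0$ and $h$ has mean zero (Hamel [6]).
- For generic $h$ it has positive length [12, 10], although it can be arbitrarily short (Kannan–Ortega [7]).
- Any prescribed finite number of geometrically distinct periodic solutions can be exceeded (Ortega [13]).
- $I(h)$ is a single point exactly when, for some $c$, a continuous family of periodic solutions fills the plane (Ortega–Tarallo [14]).

The *degeneracy problem* asks whether the last case ever occurs. It is stated as open in [9, 11]. Amster [1] calls it "one of the most famous open problems concerning the pendulum equation". To my knowledge no example was known for any $a,T,\kappa$. We show that examples exist for all of them.

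**Theorem A.** *Let $a>0$, $T>0$ and $\kappa\in\mathbb R$. There is a real-analytic $T$-periodic function $h$ with the following properties.*

1. *For $c=0$, equation (1) has a real-analytic family of solutions $X(t,\xi)$, $\xi\in\mathbb R$, with*
$$X(t+T,\xi)=X(t,\xi),\qquad X(t,\xi+2\pi)=X(t,\xi)+2\pi,\qquad \partial_\xi X>0.$$
*Every $mT$-periodic solution, $m\in\mathbb N$, belongs to this family.*
2. *For $c\neq0$, no solution of (1) is bounded on $[0,\infty)$. In particular $I(h)=\{0\}$.*
3. *If $\kappa=0$, then $h$ has mean zero.*

As in the statement of the problem, $T$ need not be the least period of $h$.

Now let $T=2\pi$ and $a<1/8$. For each $\xi\in\mathbb R$ there is exactly one $c=\beta_h(\xi)$ for which (1) has a $2\pi$-periodic solution with mean $\xi$ (see §2). This $\beta_h$ is the exact bifurcation function, and $I(h)$ is its range.

**Theorem B.** *There is $\varepsilon_0\in(0,1/8)$ with the following property. Let $0<a\le\varepsilon_0$ and $|\kappa|\le\varepsilon_0$. Let $F$ be $2\pi$-periodic, real on $\mathbb R$, and holomorphic with $|F|\le\varepsilon_0$ in the strip $|\operatorname{Im}\xi|<\log(17/a)$. Then $F=\beta_h$ for some real-analytic $2\pi$-periodic $h$.*

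For example, take $F=\delta\prod_j(1-\cos(\xi-\xi_j))$ with $\delta>0$ small. Then any prescribed finite subset of the circle is exactly the set of mean values of the $2\pi$-periodic solutions.

**Idea of the proof.** The derivative of $h\mapsto\beta_h$ is a Malkin integral with an analytic kernel. To invert it, we continue $\beta_h$ to complex $\xi$ until the complex-time singularities of the solutions reach the real axis. There the Malkin integral is close to a Cauchy integral.

We start from a limiting problem that is degenerate, but in which the pendulum makes two full turns per period. Its solutions have two singularities per period, whereas one is enough to control the bifurcation function. We use this surplus to keep all singularities away from the time $t=\pi$. At that time we undo the two turns by a fast backward rotation. The resulting error is small, and an iteration removes it.

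Replacing full turns by fast jumps is an idea used by Ortega [13]. The coordinates in §3 are of the kind used in Painlevé analysis (compare [4]). Iteration on shrinking complex domains is Kolmogorov's device.

**Conventions.** For a path from $-\pi$ to $\pi$, write $\langle f\rangle=\frac1{2\pi}\int f\,dt$. Put $f^*(t)=\overline{f(\bar t)}$, and let $N^*$ be the mirror image of a set $N$ in the real axis. Sets in the $t$-plane are understood modulo $2\pi$. The letter $A$ denotes absolute constants, which may change from line to line.

We use the standard theorems on dependence of solutions on data and parameters. One of them we call *persistence*: if a solution can be continued over a compact homotopy of paths, near which the coefficients are holomorphic, then so can nearby solutions of nearby holomorphic equations, and they stay close to it.

## 2. Theorem B implies Theorem A

Let $T=2\pi$ and $a<1/8$. Define $\mathcal G1=0$ and $\mathcal Ge^{int}=e^{int}/(-n^2+i\kappa n)$ for $n\ne0$. In the supremum norm, $\|\mathcal G\|\le\pi^2/3<4$. A periodic function $x$ has mean $\xi$ and solves (1) for some $c$ if and only if
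$$x=\xi+\mathcal G(h-a\sin x). \tag{2}$$
In that case $c=\langle a\sin x-h\rangle$.

By contraction, (2) has a unique real solution $X(\cdot,\xi)$, and this defines $\beta_h$. The solution is analytic in $\xi$, and jointly analytic if $h$ is analytic. It satisfies $X(t,\xi+2\pi)=X(t,\xi)+2\pi$ and
$$|\partial_\xi X-1|\le \frac{4a}{1-4a}<1.$$
Since $|\cos x|<2$ for $|\operatorname{Im}x|\le1$, it is also the only complex solution of (2) with $|\operatorname{Im}x|\le1$.

Given arbitrary $a,T,\kappa$, choose $n\in\mathbb N$ so large that $\tau=T/(2\pi n)$ satisfies $a\tau^2\le\varepsilon_0$ and $|\kappa|\tau\le\varepsilon_0$. Apply Theorem B with parameters $a\tau^2$, $\kappa\tau$ and $F=0$, and rescale time by $\tau$. This gives $h$ and the family $X$ of Theorem A.

Let $x$ solve (1) and be bounded on $[0,\infty)$. Then $x''+\kappa x'$ is bounded, and hence so is $x'$. Write $x(t)=X(t,\xi(t))$, and choose $t_n\to\infty$ with $\xi(t_n)\to\xi^+=\limsup_{t\to\infty}\xi(t)$. Translating by multiples of $T$ and passing to a limit gives a solution $x_\infty\le X(\cdot,\xi^+)$ of (1) that touches $X(\cdot,\xi^+)$. At the contact point the values and first derivatives agree, so
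$$c=(x_\infty-X)''\le0.$$
Using $\liminf$ gives $c\ge0$. This proves (2) of Theorem A. If $c=0$ and $x$ is $mT$-periodic, then $x$ itself touches $X(\cdot,\xi^+)$, so they coincide by uniqueness for the Cauchy problem.

Finally let $\kappa=0$. Multiply $X_{tt}+a\sin X=h$ by $X_\xi$ and integrate over $[0,T]\times[0,2\pi]$. The left side gives zero and the right side gives $2\pi\int_0^Th$. ∎

The rest of the paper proves Theorem B.

## 3. The complex equation and its singularities

For small $r,\nu\ge0$ put
$$B_\alpha(t)=\frac{e^{it}+\alpha}{1+\alpha e^{it}},\qquad b_r(t)=e^{it}B_r(t),\qquad b=b_rB_{1-\nu}^{-2},$$
where $B_1=1$. As $\nu\to0$, we have $b^{\pm1}\to b_r^{\pm1}$ in $L^1(-\pi,\pi)$, and locally uniformly in $|\operatorname{Im}t|\le1$ away from $\pi+2\pi\mathbb Z$.

For $\nu>0$, the function $b$ has modulus one and winding number zero on the real circle. Also $b(0)=1$ and $b(-t)=\overline{b(t)}$. Hence $b=e^{iH}$ with $H$ real-analytic, odd and $2\pi$-periodic.

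Set
$$e^{-2L}=a/16,\qquad \mu=e^{-4L},\qquad w=i(x-H)-2L,\qquad h=H''+\kappa H'-ik. \tag{3}$$
With $\Phi=ic$ and $p=\Phi+k$, equation (1) becomes
$$w''+\kappa w'+8be^w-8\mu b^{-1}e^{-w}=p(t). \tag{4}$$
The condition $\langle x\rangle=\xi$ becomes $\langle w\rangle=-2is$, where $s=-\xi/2-iL$.

Let $\Omega$ be a closed disc on which $b$ is holomorphic and nonzero. Put
$$W=w+\log(-4b),\qquad \gamma=-\kappa^2-\tfrac12\big(p+(\log b)''+\kappa(\log b)'\big).$$
Then (4) reads $W''+\kappa W'=2e^W-32\mu e^{-W}-2\kappa^2-2\gamma$. Define $q,Q,V,Z$ by
$$q=e^{-W/2},\qquad q'=Q=1+\kappa q+q^2V,\qquad V=Z+\gamma(t)\log q.$$
Since $W'=-2/q-2\kappa-2qV$, the equation becomes $V'=\gamma/q-2\kappa V-qV^2+16\mu q$. Taking $q$ as the independent variable, we obtain
$$\frac{dt}{dq}=\frac1Q,\qquad
\frac{dZ}{dq}=-\frac{\gamma(t)(\kappa+qV)+\gamma'(t)\log q+2\kappa V+qV^2-16\mu q}{Q}. \tag{5}$$

We use (5) in the sector $\mathcal Q(q_0)=\{|q|\le q_0,\ -\pi/2<\arg q<3\pi/2\}$. Along a ray it makes sense even if $\gamma$ is only of class $C^4$ and not holomorphic; $\gamma'$ then means the Wirtinger derivative $\partial_t\gamma$. Let $K$ be the downward cone
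$$K=\{z:\operatorname{Im}z\le-2|\operatorname{Re}z|\}.$$

**Lemma 1.** *Let $\kappa$, $\mu$, $\|\gamma\|_{C^4(\Omega)}$ and the initial value of $Z$ be bounded, and let the initial value of $t$ range over a compact subset of the interior of $\Omega$. For small $q_0$ the following hold, with uniform constants.*

*(a) For $q_1\in\mathcal Q(q_0)$, system (5) has a unique solution on the segment $[0,q_1]$ with a given value at either end. This solution, and the integrals $\int W\,dt$ and $\int e^{\kappa t}W\,dt$ along it, are $C^2$ functions of the initial value, of $(\kappa,\mu,\gamma)$ and of $q_1\ne0$. With $t_*=t(0)$,*
$$t(q)=t_*+q-\tfrac12\kappa q^2+O(|q|^3|\log|q||). \tag{6}$$

*(b) If $\gamma$ is holomorphic near $t([0,q_1])$, the solution depends holomorphically on holomorphic parameters and gives a solution of (4). If $\gamma$ is holomorphic in $|t-t_*|<2\delta$, where $\delta\le q_0$, the solution issuing from $q=0$ is holomorphic in $\mathcal Q(\delta)$. It then gives a solution of (4) in $\{|t-t_*|<\delta/2\}\setminus(t_*+K)$.*

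*(c) In the situation of (b), let a dot denote a bounded first variation of the initial value and of $\gamma$. The variation of $W$ at fixed $t$ is*
$$\dot W=\frac{2Q\,\dot t(q)}q=\frac{2\dot t_*}{t-t_*}+O\big(|\kappa|+|q||\log|q||\big). \tag{7}$$

*Proof.* The map $(t,\gamma)\mapsto(\gamma(t),\gamma'(t))$ is $C^2$ on $\Omega\times C^4(\Omega)$. The right side of (5), together with its first two derivatives in $(t,Z,\kappa,\mu,\gamma)$, is $O(1+|\log|q||)$. The substitution $q=q_1\tau^2$ therefore gives an equation on $0\le\tau\le1$ whose right side is continuous, is $C^2$ in the other variables, and is small when $q_0$ is small. The usual existence and dependence theorems apply, also with the two integrals adjoined as unknowns. Since $V=O(|\log|q||)$, integrating $1/Q$ gives (6).

If $\gamma$ is holomorphic, so are the Picard iterates. For $z=t-t_*\notin K$ with $|z|<\delta/2$, the equation $t(q)=t$ is solved by contraction in the disc $|q-z|\le|z|/4$, which lies in $\mathcal Q(\delta)$. This proves (b).

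Differentiating $W(t(q))=-2\log q$ at fixed $q$ gives $\dot W=-W'\dot t=2Q\dot t/q$. Moreover $d\dot t/dq=-q^2\dot V/Q^2$, so $\dot t=\dot t_*+O(|q|^3|\log|q||)$. Together with (6), this gives (7). ∎

## 4. The reference family

The reference equation is (4) with $\kappa=\mu=\nu=0$ and $p=0$:
$$w''+8b_re^w=0. \tag{8}$$
Put
$$E(z)=\tfrac i2\cot\tfrac z2=\frac iz+O(z).$$

**Lemma 2.** *Let $\eta>0$. For all sufficiently small $r>0$ there are a holomorphic function $\Theta$ on $|\operatorname{Im}s|\le1$, with $\Theta(s+2\pi)=\Theta(s)+2\pi$ and $\|\Theta-\mathrm{id}\|_{C^2}\le\eta$, and a holomorphic family $w_r(t,s)$ of solutions of (8), defined for $\operatorname{Im}s\le1$ and $t\in D_s$. Here*
$$D_s=\{\operatorname{Im}t>-2\}\setminus\bigcup_{j\in\mathbb Z}\big(\Theta(s+j\pi)+K\big)\quad\text{if }|\operatorname{Im}s|\le1,$$
*and $D_s=\{\operatorname{Im}t>-1/2\}$ if $\operatorname{Im}s<-1$. They have the following properties.*

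*(a) $u_r=w_r+2is$ is a holomorphic function of $\zeta=e^{it}$ and $\lambda=e^{-2is}$. It extends holomorphically, with value zero, to $\zeta=0$ and to $\lambda=0$.*

*(b) Near $t_*=\Theta(s+j\pi)$, the solution $w_r$ is of the form described in Lemma 1(b).*

*(c) For $|\operatorname{Im}s|\le1$, $t\in D_s$ and $\operatorname{Im}t\le1$, the function $\psi_r=\frac i2\partial_sw_r$ satisfies*
$$\Big|\psi_r(t,s)-\sum_{j=0}^1\Theta'(s+j\pi)\,E\big(t-\Theta(s+j\pi)\big)\Big|\le\eta.$$

*(d) Uniformly for real $x$,*
$$\operatorname{Im}\Theta(x+\tfrac32ir)=r\big(\tfrac32+2\cos x\big)+O(r^2).$$

*Proof.* Allow $r$ to be complex for the moment. For $u=w+2is$, equation (8) is
$$(\zeta\partial_\zeta)^2u=8\lambda b_re^u.$$
By the Schwarz lemma, $(\zeta\partial_\zeta)^{-1}$ has norm at most one on bounded holomorphic functions in a disc that vanish at its centre. Since $b_r=O(\zeta)$, contraction gives a solution $u_r$ near $\zeta=0$. It is holomorphic in $(\zeta,\lambda,r)$ for bounded $\lambda$ and small $r$, and satisfies (a).

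For $r=0$ the solution is explicit:
$$u_0=-2\log\big(1-e^{2i(t-s)}\big),\qquad e^W=\frac1{\sin^2(t-s)},$$
$$\psi_0=i\cot(t-s)=E(t-s)+E(t-s-\pi).$$
It is holomorphic off the downward vertical rays from the points $s+j\pi$. Near such a point, $q=\sin z$ and $Z=-1/(1+\cos z)$, where $z=t-s-j\pi$.

For small $r$, start at a fixed small distance above $s+j\pi$ and integrate (5) to $q=0$. Call the resulting time $\Theta(s+j\pi)$. This is consistent because $u_r$ is $\pi$-periodic in $s$. The function $\Theta$ is holomorphic in $(s,r)$ and equals $s$ for $r=0$. Thus
$$\Theta(s)=s+r\vartheta(s)+O(r^2),$$
with the same estimate for derivatives. Lemma 1 continues $w_r$ to a disc of fixed radius about each singular point, minus the cone. Persistence continues it to the rest of $D_s$, which stays at a fixed distance from the rays. This proves (a) and (b).

By (7), and since $E(\pm\pi)=0$, the difference in (c) is $O(|r|+|q||\log|q||)$ near the singular points. Away from them it tends uniformly to zero with $r$. This proves (c).

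For (d), let $\dot w=\partial_rw_r|_{r=0}$ and $z=t-s$. Since $\partial_r\log b_r|_{r=0}=-2i\sin t$,
$$\dot w''-\frac{2}{\sin^2z}\,\dot w=-\frac{4i\sin(s+z)}{\sin^2z}.$$
The homogeneous equation has the solution $J=1-z\cot z=z^2/3+O(z^4)$. By (7), $\dot w=2\vartheta(s)/z+O(1)$. Using Cauchy's estimate for $\dot w'$, we see that $\dot w'J-\dot wJ'\to-2\vartheta(s)$ as $z\to0$ along $i\mathbb R_+$. By (a), the same expression tends to zero as $z\to i\infty$. Integrating its derivative along $z=iv$ gives
$$\vartheta(s)=2\int_0^\infty\frac{v\coth v-1}{\sinh^2v}\,\sin(s+iv)\,dv.$$
Hence, for real $x$,
$$\operatorname{Im}\vartheta(x)=2\cos x\int_0^\infty\frac{v\coth v-1}{\sinh v}\,dv=2\cos x\,\Big[-\frac v{\sinh v}\Big]_0^\infty=2\cos x.\qquad∎$$

## 5. A Cauchy integral on an arc

Put
$$S_y=[-2\pi/3,2\pi/3]+iy,\qquad C(z)=E(z)-\tfrac12=\frac1{e^{-iz}-1}.$$
Fix a smooth $\chi:\mathbb R/2\pi\mathbb Z\to[0,1]$, supported in $(-2\pi/3,2\pi/3)$, with $\chi(x)+\chi(x+\pi)=1$.

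Let $f$ be $\pi$-periodic, holomorphic near $\{\operatorname{Im}s\le y\}$, and zero at $-i\infty$. Let $\|f\|$ be its supremum on this half-plane. Let $U\subset\{|\operatorname{Im}s|<1\}$ be an open rectangle of width at most $3\pi/2$ containing $S_y$, and put $U_y=U\cap\{\operatorname{Im}s\le y\}$. For $\theta$ holomorphic near $U_y$ with $\|\theta-\mathrm{id}\|_{C^2(U_y)}\le2\eta$, define
$$g_\theta(t)=\frac1{2\pi}\int_{S_y}\chi(\operatorname{Re}\sigma)f(\sigma)\,C(\theta(\sigma)-t)\,\theta'(\sigma)\,d\sigma. \tag{9}$$
This function is $2\pi$-periodic, holomorphic off $\theta(S_y)$, and zero at $-i\infty$.

**Lemma 3.** *Let $\eta$ be smaller than a suitable absolute constant.*

*(a) $g_{\mathrm{id}}(s)+g_{\mathrm{id}}(s+\pi)=f(s)$ for $\operatorname{Im}s<y$.*

*(b) For distinct $\sigma,s\in U_y$,*
$$\big|\theta'(\sigma)C(\theta(\sigma)-\theta(s))-C(\sigma-s)\big|\le A\eta.$$
*For $\theta=\Theta$ this holds for all $\sigma\not\equiv s\pmod{2\pi}$ in the strip $|\operatorname{Im}s|\le1$.*

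*(c) $|g_\theta|\le A\|f\|$ everywhere off $\theta(S_y)$.*

*Proof.* For $\operatorname{Im}z>0$ we have $C(z)=\sum_{n\ge1}e^{inz}$. Hence
$$f(s)=\frac1{2\pi}\int_{-\pi+iy}^{\pi+iy}f(\sigma)C(\sigma-s)\,d\sigma\qquad(\operatorname{Im}s<y). \tag{10}$$
Part (a) follows from (10), the periodicity of $f$ and the identity for $\chi$.

The function $C(z)-i/z$ is holomorphic for $|\operatorname{Re}z|<2\pi$, so it contributes at most $A\eta$ in (b). The pole contributes
$$\left|\frac{\theta'(\sigma)(\sigma-s)-\theta(\sigma)+\theta(s)}{(\theta(\sigma)-\theta(s))(\sigma-s)}\right|\le\frac{\eta}{1-2\eta},$$
by Taylor's formula. For $\Theta$, periodicity reduces the claim to the case $|\operatorname{Re}(\sigma-s)|\le\pi$.

For (c), subtract $\chi(\operatorname{Re}s)$ times (10) from $g_{\mathrm{id}}(s)$. The resulting kernel $(\chi(\operatorname{Re}\sigma)-\chi(\operatorname{Re}s))C(\sigma-s)$ is bounded, so $|g_{\mathrm{id}}(s)|\le A\|f\|$ for $\operatorname{Im}s<y$. By (b), the boundary values of $g_\theta$ on the lower side of the arc are bounded by $A\|f\|$.

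The density in (9) is smooth and vanishes near the endpoints. By the Sokhotski–Plemelj theorem, $g_\theta$ is continuous up to each side of the arc, with a jump of modulus at most $\|f\|$. The maximum principle on the sphere of the variable $e^{it}$, slit along the arc, gives (c). ∎

## 6. Continuation of the bifurcation function

From now on $\eta$ is a small absolute constant; the last condition on it appears in §8. Fix a small $r>0$ as in Lemma 2, with $3r<\log(17/16)$. Put
$$\rho=\tfrac32r,\qquad \Sigma=\Theta(S_\rho).$$
The images of horizontal lines under $\Theta$ are ordered graphs of small slope. Lemma 2(d) gives the two facts on which the construction rests:

- The arc $\Sigma$ lies strictly above the real axis, because $\frac32-1>0$.
- The curve $\Theta(\mathbb R+i\rho)$ lies strictly below the real axis over $5\pi/6\le|\operatorname{Re}t|\le\pi$, because $\frac32-\sqrt3<0$.

Let $\mathcal R_s$ be the set of $t\in D_s$ with $\operatorname{Im}t\ge0$ that are neither on $\Sigma$ nor vertically above it. Its vertical sections are intervals.

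Let $\mathcal X$ be the space of complex $2\pi$-periodic $C^4$ functions on $|\operatorname{Im}t|\le1$. They need not be holomorphic. Write $\omega=(\kappa,\mu,\nu)$. The letter $M$ denotes constants that may depend on $r$ and on the choices made in this section.

Given a path from $-\pi$ to $\pi$ and $k\in\mathcal X$, consider the following problem.

> $(P_s)$ Find $(w(-\pi),w'(-\pi),\Phi)\in\mathbb C^3$ such that the solution of (4) along the path, with $p=\Phi+k$, has the same Cauchy data at both ends and satisfies $\langle w\rangle=-2is$.

The problem is invariant under $(s,w)\mapsto(s+\pi,w-2\pi i)$. All our paths are real near $\pm\pi$. On those parts the solution depends holomorphically on the coefficients $b,b^{-1}\in L^1$. Hence solutions, and their derivatives in the other parameters, are continuous in $\nu$ down to $\nu=0$.

For $(\omega,k)=0$ and any path in $D_s$, the pair $(w_r,\Phi=0)$ solves $(P_s)$, by Lemma 2(a).

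**This solution is nondegenerate.** An element of the kernel of the linearization is a periodic $v$ with $\langle v\rangle=0$ and $v''+8b_re^{w_r}v=\text{const}$. It extends holomorphically to $D_s$. Move the path to a horizontal line so high that $|8b_re^{w_r}|<1/4$ on it. There $v=-\mathcal G(8b_re^{w_r}v)$. So $v=0$, and the constant is zero too.

### 6.1. Charts along the line $\operatorname{Im}s=\rho$

Fix $s_0$ with $\operatorname{Im}s_0=\rho$ and $-\pi\le\operatorname{Re}s_0<0$. For $j=0,1$ put $t_j^0=\Theta(s_0+j\pi)$. Call $j$ *active* if $t_j^0\in\Sigma$.

Start with the path $[-\pi,\pi]$. For each $j$ with $\operatorname{Im}t_j^0\ge0$, replace a piece of it by a tent with sides of slope $\pm1$, as follows.

- If $j$ is inactive, put the apex slightly above $t_j^0$.
- If $j$ is active, put the apex at $t_j^0$. For the top parts of the two sides take the curves $t([q_-,0])$ and $t([0,q_+])$ of Lemma 1, where $q_-=q_1e^{5\pi i/4}$ and $q_+=q_1e^{-\pi i/4}$. We call these curves the *legs*. Choose $q_1>0$ so small that they lie in the open upper half-plane.

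Apart from the active apexes, this path lies in $\mathcal R_{s_0}$. It is real near $\pm\pi$ and has length less than $9$.

For data near those of $w_r(\cdot,s_0)$ and small $(\omega,k)$, we integrate as follows. Use (4) along the path until the foot of a left leg. Compute $q$ and $Z$ there. Integrate (5) along the ray to $q=0$, and call the time reached $t_j$. Continue along the ray to $q_+$. Then return to $(w,w')$, join the endpoint to the fixed path by a short segment, and continue with (4). The legs now move with the data.

By Lemma 1(a), this procedure is $C^2$ in the data and in $k$, with derivatives continuous in all variables, including $\omega$.

Suppose $k$ is holomorphic near the resulting path, including the points $t_j$. By Lemma 1(b) we may replace each active apex by a small arc $|q|=\delta$ passing above $t_j$, without changing the outcome. We call the result the *rounded path*. In this case the procedure is ordinary analytic continuation, and it is holomorphic in the data. This applies in particular at $(\omega,k)=0$.

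By nondegeneracy, the real implicit function theorem solves $(P_s)$ for $s$ in a closed square centred at $s_0$ and for small $(\omega,k)$. It gives functions
$$\Phi(s;k),\qquad t_j(s;k)\quad(j\text{ active}),$$
where we suppress $\omega$. They are $C^2$ in $(s,k)$. Their derivatives of order at most two are continuous in $(s,k,\omega)$ and bounded by $M$. At $(\omega,k)=0$ the two functions equal $0$ and $\Theta(s+j\pi)$.

Take $q_1$, the square and $(\omega,k)$ so small that the following hold:

- The side of the square is less than $\pi/12$.
- For inactive $j$, $\operatorname{Re}(s+j\pi)$ stays outside $[-2\pi/3,2\pi/3]$ modulo $2\pi$.
- The path, legs excepted, stays in $\mathcal R_s$, at a positive distance from $\Sigma$ and from the cones.
- The legs stay in the open upper half-plane. For each point $t_j+v$ of a leg, the direction of $v$ is within $\pi/20$ of a downward diagonal. This is possible by (6).

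The last condition implies
$$\operatorname{Im}v\le-|v|/2. \tag{11}$$

The interiors of finitely many such squares cover the line $\operatorname{Im}s=\rho$ modulo $\pi$. Choose a small $d\in(0,\rho/2)$ and cut them down to open rectangles $\Delta$ of common height $|\operatorname{Im}s-\rho|<2d$. These are the *charts*. The union of the sets $\Delta+j\pi$ with $j$ active is a rectangle $U\supset S_\rho$ of the kind used in §5.

### 6.2. The region $\operatorname{Im}s\le\rho-d$

Let $\Gamma$ be the upper envelope of the real axis and the curve $\Theta(\mathbb R+i(\rho-d/2))$, over $|\operatorname{Re}t|\le\pi$. This graph lies in $\mathcal R_s$ for every $s$ with $\operatorname{Im}s\le\rho-d$.

With $u=w+2is$, $\lambda=e^{-2is}$ and $\tilde\lambda=\mu/\lambda$, problem $(P_s)$ asks for a periodic solution of
$$u''+\kappa u'+8\lambda be^u-8\tilde\lambda b^{-1}e^{-u}=\Phi+k,\qquad\langle u\rangle=0.$$
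Treat $\tilde\lambda$ as an independent small parameter. The implicit function theorem solves this problem along $\Gamma$, uniformly for $\lambda$ in the compact disc $|\lambda|\le e^{2(\rho-d)}$. If $\operatorname{Im}s\ge-L-1$, then $|\tilde\lambda|\le e^2\sqrt\mu$. So for small $(\omega,k)$ with $\mu>0$ we obtain a holomorphic $\pi$-periodic function $\Phi$ on
$$-L-1\le\operatorname{Im}s\le\rho-d.$$

### 6.3. Gluing

Let $(\omega,k)=0$, and let $s$ lie in the closure of a chart, with $\operatorname{Im}s\le\rho-d$. Round the chart path with the fixed radius $\delta=\min(d,q_1)/10$. The rounded path lies in $\mathcal R_s$. Moving its points vertically deforms it into $\Gamma$ within $\mathcal R_s$, and this homotopy is stationary near $\pm\pi$.

By compactness there is a closed neighbourhood $N$ of $\Sigma$, in the open upper half-plane, that is disjoint from all of the following:

- these homotopies, and the discs of radius $3\delta$ about the corresponding singular points;
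- the closed region between $\Gamma$ and the real axis;
- all chart paths, legs excepted.

For $\rho-d<y\le\rho$, call $k\in\mathcal X$ **good up to height $y$** if:

- $k^*=-k$, and $k$ is holomorphic off $N\cup N^*$;
- in every chart, $k$ is holomorphic near the closed legs whenever $\operatorname{Im}s\le y$.

**Proposition 4.** *Let $(\omega,k)$ be small, with $\mu,\nu>0$, and let $k$ be good up to height $y$.*

*(a) The functions $\Phi$ constructed above form one $\pi$-periodic function, holomorphic near $-L\le\operatorname{Im}s\le y$. With $h$ as in (3),*
$$\Phi(-\xi/2-iL)=i\beta_h(\xi)\qquad(\xi\in\mathbb R). \tag{12}$$

*(b) The formula $\theta(s+j\pi)=t_j(s;k)$, for active $j$, defines one function holomorphic near $U_y$. As $(\omega,k)\to0$, $\|\theta-\Theta\|_{C^2(U_y)}\to0$.*

*The smallness condition and the convergence are uniform in $y$.*

*Proof.* In each chart, $\Phi$ and $t_j$ are holomorphic near every point with $\operatorname{Im}s\le y$, by §6.1.

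For $\operatorname{Im}s\le\rho-d$, persistence shows that continuation along the rounded path and along $\Gamma$ give the same result for all data near the reference data. By local uniqueness in the implicit function theorem, the chart solution is the solution of §6.2. Thus overlapping charts give the same solution for these $s$, and hence the same $\Phi$ and the same singular times. Every overlap is a rectangle containing such $s$, so the identity theorem completes the gluing. The convergence in (b) follows from the continuity of the derivatives of $t_j$.

On $\operatorname{Im}s=-L$ we have $|\lambda|=|\tilde\lambda|=\sqrt\mu$, which is small. By persistence we may move $\Gamma$ to the real axis, and $|u|\le1$ there. The function $h$ is real on $\mathbb R$ because $k^*=-k$. So $x=H+\xi-iu$ solves (2) and has $|\operatorname{Im}x|\le1$. By §2 it equals $X(\cdot,\xi)$, which gives (12). ∎

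## 7. The derivative of the bifurcation function

For inactive $j$ put $t_j=\Theta(s+j\pi)$. The next lemma is Malkin's formula, together with an estimate of its kernel that is uniform up to the singular points.

**Lemma 5.** *Let $(\omega,k)$ be sufficiently small, let $k$ be good up to height $y$, and let $s$ lie in a chart, with $\operatorname{Im}s\le y$. Let $\dot k\in\mathcal X$ be holomorphic near the chart path. Along the rounded path, with any sufficiently small rounding radius,*
$$D_k\Phi(s;k)\,\dot k=-\langle\psi\dot k\rangle,\qquad \psi(t)=\sum_{j=0}^1c_jE(t-t_j)+R(t), \tag{13}$$
*where $|c_j-1|\le2\eta$ and $|R|\le3\eta$.*

*Proof.* Put $P=8be^w+8\mu b^{-1}e^{-w}$. We first find a constant $\ell$ and a function $\phi$ on the path such that
$$\phi''+\kappa\phi'+P\phi=\ell e^{-\kappa t},\qquad \psi:=e^{\kappa t}\phi\ \text{ is periodic},\qquad\langle\psi\rangle=1. \tag{14}$$
Here periodic means that the Cauchy data at the two ends agree.

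Such a $\phi$ is a first variation of $w$, produced by varying the Cauchy data and by varying $p$ in the direction $e^{-\kappa t}$. So (14) is a linear system for $(\phi(-\pi),\phi'(-\pi),\ell)$. Its coefficients are derivatives of the procedure in §6.1, and are continuous in $(s,\omega,k)$. At $(\omega,k)=0$ its matrix is the invertible linearization of $(P_s)$, and its solution is $\phi=\psi_r$, $\ell=0$. Hence (14) is solvable for small $(\omega,k)$, and its solution converges to this one, uniformly in $s$.

The function $\psi$ satisfies $\psi''-\kappa\psi'+P\psi=\ell$. The variation $v$ of the solution of $(P_s)$ in the direction $\dot k$ is periodic, has mean zero, and satisfies
$$v''+\kappa v'+Pv=\dot\Phi+\dot k.$$
Multiplying by $\psi$ and integrating by parts gives $\dot\Phi+\langle\psi\dot k\rangle=\ell\langle v\rangle=0$. This is the first formula in (13).

For inactive $j$ put $c_j=\Theta'(s+j\pi)$. For active $j$ put $c_j=-2ie^{\kappa t_j}\dot t_j$, where $\dot t_j$ is the variation of $t_j$ corresponding to $\phi$. At $(\omega,k)=0$ this again equals $\Theta'(s+j\pi)$. So $|c_j-1|\le2\eta$ for small $(\omega,k)$.

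On the legs and the rounding arc at an active point $t_j$, formula (7) gives
$$R(t)=-c_{1-j}E(t_j-t_{1-j})+O\big(|\kappa|+|q||\log|q||\big).$$
The constant is independent of $s$, of $(\omega,k)$ and of the rounding radius. At $(\omega,k)=0$ the first term has modulus at most $\eta$, as one sees by letting $q\to0$ in Lemma 2(c). Hence there is a fixed $q_2>0$ such that $|R|\le3\eta$ for $|q|\le q_2$ and small $(\omega,k)$.

On the rest of the path, $R$ converges uniformly to its reference value as $(\omega,k)\to0$. That value is bounded by $\eta$, again by Lemma 2(c). ∎

## 8. Proof of Theorem B

Put $\widetilde F(s)=iF(-2(s+iL))$. Since $2L+2\rho<\log(17/a)$, this function is holomorphic near $-L\le\operatorname{Im}s\le\rho$. It is $\pi$-periodic, bounded by $\varepsilon_0$, and purely imaginary on $\operatorname{Im}s=-L$.

For a small $e_0>0$ set
$$e_n=2^{-n}e_0,\qquad\delta_n=e_n^{1/10},\qquad y_0=\rho,\qquad y_{n+1}=y_n-\delta_n.$$
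Since $\sum\delta_n\le A\delta_0$, all $y_n$ are as close to $\rho$ as we wish. In particular we may assume $y_n>\rho-d>0$.

We construct $k_0=0,k_1,k_2,\dots$ with the following three properties.

**(i)** $k_n$ is good up to height $y_n$. Let $\Phi_n$ and $\theta_n$ be the functions given by Proposition 4. Let $\Sigma_n=\theta_n(S_{y_n})$, and let $N_n$ be the closed $\delta_n/10$-neighbourhood of $\Sigma_n$.

**(ii)** For $m<n$, the difference $k_{m+1}-k_m$ is holomorphic off $N_m\cup N_m^*$, and $\|k_{m+1}-k_m\|_{\mathcal X}\le A\delta_m^6$.

**(iii)** Let $\Psi_n$ be $\Phi_n-\widetilde F$ minus its constant Fourier coefficient. Then $|\Psi_n|\le e_n$ on $\operatorname{Im}s=y_n$.

By (ii), $\|k_n\|_{\mathcal X}\le A\delta_0^6$. So if $e_0$ and $\omega$ are small, the results of §§6–7 apply at every step, $\|\theta_n-\mathrm{id}\|_{C^2}\le2\eta$, and $N_n\subset N$.

The constants are chosen in the following order: $\eta$, then $r$ and the objects of §6, then $e_0$, and finally $\nu>0$ and $\varepsilon_0$. Recall that $\mu=(a/16)^2$. The function $k_0=0$ is good up to height $\rho$, and $\Phi_0\to0$ uniformly on $\operatorname{Im}s=\rho$ as $\omega\to0$. Hence (i)–(iii) hold for $n=0$ when $\nu$ and $\varepsilon_0$ are small. Assume that they hold up to $n$.

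**Step 1: the correction.** Write $\Psi_n=\sum_{l\ne0}\alpha_le^{-2ils}$. By (iii), $|\alpha_l|\le e_n$ for $l\ge1$. By (12), $\Psi_n$ is purely imaginary on $\operatorname{Im}s=-L$, so
$$|\alpha_{-l}|=\mu^l|\alpha_l|\qquad(l\ge1). \tag{15}$$
Put $f=\sum_{l\ge1}\alpha_le^{-2ils}$. Then
$$|\Psi_n-f|\le2\mu e_n\quad\text{for }0\le\operatorname{Im}s\le y_n,\qquad\|f\|\le2e_n. \tag{16}$$

Let $g=g_{\theta_n}$ be given by (9) with $y=y_n$. Lemma 3(c) gives $|g|\le Ae_n$. Multiply $g$ by a periodic cutoff that vanishes within distance $\delta_n/30$ of $\Sigma_n$, equals one outside $N_n$, and has derivatives of order $l\le4$ bounded by $A\delta_n^{-l}$. Call the product $\tilde g$. Cauchy's estimates give
$$\|\tilde g\|_{\mathcal X}\le Ae_n\delta_n^{-4}=A\delta_n^6.$$
Set
$$\dot k=\tilde g-\tilde g^*,\qquad k_{n+1}=k_n+\dot k.$$
Then $k_{n+1}^*=-k_{n+1}$, and (ii) holds for $n+1$.

**Step 2: the legs avoid all cutoffs.** Let $m\le n$, let $k$ be $k_n$ or $k_{n+1}$, and let $s$ lie in a chart, with $\operatorname{Im}s\le y_{n+1}$. We claim that the legs miss $N_m$.

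By (ii), $\|k-k_m\|_{\mathcal X}\le A\delta_m^6$. A point of a leg therefore has the form
$$t=\theta_m(s+j\pi)+v+O(M\delta_m^6),$$
with $v$ as in (11). For $\sigma\in S_{y_m}$ put $z=\sigma-s-j\pi$. Then $\operatorname{Im}z\ge\delta_m$, so
$$|z-v|\ge\delta_m+|v|/2,\qquad |z|\le3|z-v|.$$
Since $|\theta_m'-1|\le2\eta$ on the convex set $U_{y_m}$,
$$|\theta_m(\sigma)-t|\ge(1-6\eta)|z-v|-M\delta_m^6\ge\delta_m/2,$$
provided $e_0$ is small. This proves the claim.

The legs lie in the upper half-plane, so they also miss $N_m^*$. Hence (i) holds for $n+1$.

**Step 3: the error is halved.** Let $s$ lie in a chart, with $\operatorname{Im}s=y_{n+1}$, and consider the chart path for $k_n$. By Step 2 it misses $N_n\cup N_n^*$. So $\dot k=g-g^*$ near it, and Lemma 5 applies.

The arc $\Sigma_n$ is connected, is disjoint from the rounded path, and contains points vertically above the real portion of the path. So it lies above the path. The arc $\Sigma_n^*$ and the points $t_0,t_1$ lie below the path, because the downward rays from them miss it. Moving the path to $-i\infty$ for $g$, and to $+i\infty$ for $g^*$, gives
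$$\langle E(\cdot-t_j)\,g\rangle=g(t_j),\qquad\langle E(\cdot-t_j)\,g^*\rangle=0.$$
The path has length at most $10$, and $|g|,|g^*|\le Ae_n$. Hence (13) yields
$$\big|D_k\Phi(s;k_n)\,\dot k+g(t_0)+g(t_1)\big|\le A\eta e_n. \tag{17}$$

We next show that
$$|g(t_j)-g_{\mathrm{id}}(s+j\pi)|\le A\eta e_n\qquad(j=0,1). \tag{18}$$
For active $j$ we have $t_j=\theta_n(s+j\pi)$, and (18) follows from Lemma 3(b). For inactive $j$, the point $t_j=\Theta(s+j\pi)$ stays at a fixed positive distance from $\Theta(S_{y_n})$. By Proposition 4(b), replacing $\theta_n$ by $\Theta$ changes the kernel of (9) at $t=t_j$ by at most $\eta$, if $e_0$ and $\omega$ are small. Lemma 3(b) for $\Theta$ then gives (18).

Combining (17), (18) and Lemma 3(a), we get
$$|D_k\Phi(s;k_n)\,\dot k+f(s)|\le A\eta e_n.$$
By Taylor's formula in the chart,
$$|\Phi_{n+1}(s)-\Phi_n(s)-D_k\Phi(s;k_n)\,\dot k|\le M\|\dot k\|_{\mathcal X}^2\le M\delta_n^2e_n.$$
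Together with (16), this gives
$$|\Psi_n+\Phi_{n+1}-\Phi_n|\le\big(2\mu+A\eta+M\delta_n^2\big)e_n\qquad\text{on }\operatorname{Im}s=y_{n+1}.$$

The constant $A$ here is absolute, so we may choose $\eta$ at the outset with $A\eta\le1/8$. For small $e_0$ and $\mu$ the right side is then at most $e_n/4$. Subtracting the constant Fourier coefficient at most doubles this bound. So $|\Psi_{n+1}|\le e_n/2$ on $\operatorname{Im}s=y_{n+1}$, and the induction is complete.

**The limit.** By (ii), $k_n$ converges in $\mathcal X$ to a function $k$. It satisfies $k^*=-k$ and is holomorphic off $N\cup N^*$, hence in a neighbourhood of the real axis. Therefore
$$h=H''+\kappa H'-ik$$
is real on $\mathbb R$, analytic and $2\pi$-periodic.

Let $h_n=H''+\kappa H'-ik_n$. Then $h_n\to h$ uniformly on $\mathbb R$, so $\beta_{h_n}\to\beta_h$ uniformly, by (2). By (15),
$$|\Psi_n|\le2e_n\sum_{l\ge1}e^{-2lL}\longrightarrow0\qquad\text{on }\operatorname{Im}s=-L.$$
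In view of (12), $\beta_h-F$ is therefore a real constant $c_0$. Since $\beta_{h+c_0}=\beta_h-c_0$, the forcing $h+c_0$ has bifurcation function $F$. This proves Theorem B, and with it Theorem A. ∎
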